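\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{The Classification of Constant Mean Curvature Trinoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\SL}{\mathrm{SL}_2(\bbC)}
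\newcommand{\SU}{\mathrm{SU}_2}
\newcommand{\id}{\mathrm{I}}
\newcommand{\half}{\tfrac12}
\newcommand{\fourth}{\tfrac14}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We classify the constant mean curvature immersions of the thrice-punctured
sphere into $\bbR^3$ with Delaunay ends, allowing nodoid and multiply
wrapped ends, and determine which of them are Alexandrov embedded.
\end{abstract}

\maketitle

\section*{Introduction}

We call a conformal immersion of $\Sigma=\bbP^1\setminus\{0,1,\infty\}$
into $\bbR^3$ a \emph{trinoid} if it has constant mean curvature (CMC)
$1$ and each end converges to a Delaunay surface. The $k$th end has a
weight $w_k\in(-\infty,1]\setminus\{0\}$, positive for unduloids and
negative for nodoids, and wraps $m_k\ge1$ times around its limit.

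The earliest examples are due to Kapouleas~\cite{kap}.
Gro\ss e-Brauckmann, Kusner and Sullivan~\cite{gks} classified the
Alexandrov embedded trinoids. Schmitt~\cite{sch} used the
Dorfmeister--Pedit--Wu (DPW) method~\cite{dpw} to produce a trinoid $f_W$
with once-wrapped ends whenever the weights and the necksizes
$n_k=\half(1-\sqrt{1-w_k})$ satisfy
\begin{gather}
 \abs{n_1}+\abs{n_2}+\abs{n_3}\le1,\qquad
 \abs{n_i}\le\abs{n_j}+\abs{n_k},\label{eq:neck}\\
 \abs{w_i}\le\abs{w_j}+\abs{w_k}\label{eq:weight}
\end{gather}
for $\{i,j,k\}=\{1,2,3\}$. See also \cite{dw,skkr} for the construction,
\cite{krs,kob} for the asymptotics, and \cite{kss} for further trinoids
obtained by dressing.

Among the open questions in~\cite{sch} are the classification of all
trinoids and the Alexandrov embeddedness of $f_W$ for positive weights.
The latter is raised in \cite{gks,skkr} as well. Traizet~\cite{tra},
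using~\cite{rau}, proved Alexandrov embeddedness for DPW surfaces with
small necks.

This paper answers both questions. The answers are expressed by the
entire function
\[
 \Delta(x)=16\prod_{\pm,\pm}\cos\pi(\mu_1\pm\mu_2\pm\mu_3),\qquad
 \mu_k=\tfrac{m_k}{2}\sqrt{1-w_kx}.
\]
A trinoid with prescribed ends exists if and only if $\Delta\le0$ on
$[0,1]$. For once-wrapped ends this says that
\eqref{eq:neck}--\eqref{eq:weight} are necessary as well as sufficient.
To each of the infinitely many zeros of $\Delta$ off $[0,1]$ we attach an
explicit tree with a base vertex. The trinoids with the prescribed ends
correspond bijectively to the choices of one vertex in each tree, all but
finitely many being the base vertex (theorem~\ref{thm:main}). If the zeros
are simple, such a choice is just a finite set of zeros. For once-wrapped
ends of positive weight, the Alexandrov embedded trinoids are $f_W$ and at
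most one explicit dressing of it (theorem~\ref{thm:alex}).

The main step reverses the DPW construction. Given any trinoid, we solve
a $\bar\partial$-problem to show that near $\lambda=0$ its frame comes from
one fixed hypergeometric potential. The remaining freedom is algebraic: it
is the choice of a monodromy-invariant lattice at each spectral value
where the monodromy is reducible.

Several ideas are borrowed. The potential and the unitarization
lemma~\ref{lem:glue} come from \cite{sch,skkr}. Our asymptotic analysis
follows the strategy of \cite{krs}; see also \cite{kob,rau}. Dressing at
reducible spectral values is studied in \cite{kss,dk}, and the principle
that monodromy determines a surface up to such dressing appears for
compact surfaces in~\cite{hel}. Potentials for $n$-noids are discussed
in~\cite{gps}. The theorems of \cite{gks,kks,tra} are needed only for
theorem~\ref{thm:alex}.

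\subsection*{Outline of the paper}\mbox{}

Section~\ref{sec:prelim} (Preliminary) fixes conventions for frames,
potentials and simple factors.

Section~\ref{sec:del} (Delaunay ends) proves the asymptotics
theorem~\ref{thm:asym}, for every weight and wrapping number.

Section~\ref{sec:pot} (The potential of a trinoid) shows that all trinoids
come from hypergeometric potentials (theorem~\ref{thm:normal}).

Section~\ref{sec:lat} (Unitarizers and invariant lattices) finds all ways
to unitarize the monodromy (theorem~\ref{thm:lat}).

Section~\ref{sec:class} (Classifying trinoids) contains
theorems~\ref{thm:main} and~\ref{thm:alex}.

\section{Preliminary}\label{sec:prelim}

\subsection{Frames and potentials}

\begin{notation}
Write $\calC_r=\{\abs\lambda=r\}$, $\calD_r=\{\abs\lambda<r\}$,
$\calA_r=\{r<\abs\lambda<1/r\}$ and $\calD=\calD_1$. A superscript
$\times$ removes the origin. Put
$X^*(\lambda)=\overline{X(1/\bar\lambda)}^{\,t}$. A \emph{unitary loop} is
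a holomorphic map $N:\bbC^\times\to\SL$ with $N^*=N^{-1}$. The function
\[
 x=\fourth(2-\lambda-\lambda^{-1})
\]
maps $\bbS^1$ onto $[0,1]$, and $\calD^\times$ biholomorphically onto
$\bbC\setminus[0,1]$. Rigid motions preserve orientation, and surfaces are
oriented by the mean curvature vector.
\end{notation}

A conformal CMC $1$ immersion $f$ is determined up to rigid motion by its
metric $4e^{2u}\abs{dz}^2$ and a holomorphic differential $q\,dz^2$, a
fixed multiple of the Hopf differential. They satisfy
\begin{equation}\label{eq:gauss}
 u_{z\bar z}+e^{2u}-\abs q^2e^{-2u}=0,
\end{equation}
which is the flatness of $\alpha=U\,dz+V\,d\bar z$, where
\[
 U=\begin{pmatrix}\half u_z&\lambda^{-1}e^u\\ qe^{-u}&-\half u_z\end{pmatrix},
 \qquad
 V=-\begin{pmatrix}\half u_{\bar z}&\bar qe^{-u}\\
 \lambda e^u&-\half u_{\bar z}\end{pmatrix}.
\]
A \emph{frame} is a solution of $dF=F\alpha$ on the universal cover with
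$F^*=F^{-1}$. The immersion is recovered as
$f=-2i(\partial_\lambda F)F^{-1}|_{\lambda=1}\in\mathfrak{su}_2$. It
descends from the cover if the monodromy of $F$ is
$\pm\id+O((\lambda-1)^2)$.

For $0<r\le1$, a loop $\Psi:\calC_r\to\SL$ has a unique Iwasawa
factorization $\Psi=FB$ \cite{ps,mci}. Here $F$ extends to $\calA_r$ with
$F^*=F^{-1}$, while $B$ extends to $\calD_r$ and $B(0)$ is upper triangular
with positive diagonal. The factors are smooth functions of $\Psi$ in the
Sobolev space $H^1(\calC_r)$, and are analytic loops if $\Psi$ is.

Let $\lambda R(z,\lambda)$ be holomorphic in $z$ and entire in $\lambda$.
The solutions of
\begin{equation}\label{eq:ode}
 d\Psi=\Psi\begin{pmatrix}0&\lambda^{-1}\\ \lambda R&0\end{pmatrix}dz
\end{equation}
have columns $(\lambda Y_z,Y)$, where $Y_{zz}=RY$. We always take
$\det\Psi=1$. By~\cite{dpw}, the Iwasawa factor $F$ of $\Psi$ is a frame,
with
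\[
 e^u=B_{11}(0)^2,\qquad q=(\lambda R)|_{\lambda=0}.
\]
If $\Psi$ is holomorphic on $\calD_\epsilon^\times$, then $F$ is independent
of $r<\epsilon$ and extends to $\bbC^\times$. If the monodromy of $\Psi$
consists of unitary loops, it is also the monodromy of $F$, and $u$ is
single valued.

Under a change of coordinate with $j=dz/d\zeta$, the quantities
$u$, $q$, $Y$, $F$ become
\begin{equation}\label{eq:change}
 u+\log\abs j,\quad j^2q,\quad j^{-1/2}Y,\quad
 F\diag\bigl((j/\abs j)^{1/2},(j/\abs j)^{-1/2}\bigr).
\end{equation}
At the punctures $0,1,\infty$ we use the \emph{cylinder coordinates}
$\zeta=t+iy$ given by $e^{-\zeta}=z$, $z-1$, $1/z$. In these coordinates
$R$ becomes $j^2R+\fourth$, and the monodromy around the puncture changes
sign.

\subsection{Simple factors}

For $a\in\calD^\times$ and a line $\ell\subset\bbC^2$ with orthogonal
projection $\pi_\ell$, put
\[
 \beta_a=\frac{\lambda-a}{1-\bar a\lambda},\qquad
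 g_{a,\ell}=\beta_a\pi_\ell+(\id-\pi_\ell),\qquad
 \hat g_{a,\ell}=\beta_a^{-1/2}g_{a,\ell}.
\]
Then $g_{a,\ell}^*=g_{a,\ell}^{-1}$. The map
$\hat g_{a,\ell}:\calD_{\abs a}\to\SL$ is defined up to sign, and its
inverse is $\hat g_{a,\ell^\perp}$. Replacing $\Psi$ by
$\hat g_{a,\ell}\Psi$ is called \emph{simple factor dressing}, and effects
a Bianchi--B\"acklund transformation \cite{tu,kss}.

\begin{lemma}\label{lem:sf}
(i) Let $\Psi=FB$ on $\calC_r$, let $r<\abs a<1$, and let
$\psi=F(z,a)^{-1}v$ with $0\ne v\in\ell$. Dressing by $\hat g_{a,\ell}$
replaces $u$ by
\begin{equation}\label{eq:back}
 \tilde u=u+\log\frac{\abs a^2\abs{\psi_1}^2+\abs{\psi_2}^2}
 {\abs a\,(\abs{\psi_1}^2+\abs{\psi_2}^2)}.
\end{equation}

(ii) If $N$ is a unitary loop and $N(a)\ell=\ell$, then
$g_{a,\ell}Ng_{a,\ell}^{-1}$ is a unitary loop.
\end{lemma}

\begin{proof}
Let $\ell'=\bbC\psi$. The only possible polar term of
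$g_{a,\ell}Fg_{a,\ell'}^{-1}$ at $a$ is
$\beta_a^{-1}(\id-\pi_\ell)F\pi_{\ell'}$, and its numerator vanishes at
$a$. By reality there is no pole at $1/\bar a$ either. So, up to a constant
unitary matrix between the factors,
$(g_{a,\ell}Fg_{a,\ell'}^{-1})(\hat g_{a,\ell'}B)$ is the Iwasawa
factorization of $\hat g_{a,\ell}\Psi$. Hence $e^{\tilde u}$ is the squared
length of the first column of $(\hat g_{a,\ell'}B)(0)$, which gives (i).
The same computation with $N$ in place of $F$ gives (ii).
\end{proof}

\section{Delaunay ends}\label{sec:del}

\subsection{Delaunay solutions}

\begin{definition}
A \emph{type} is a pair $(m,w)$ with $m\in\bbZ_{\ge1}$ and
$w\in(-\infty,1]\setminus\{0\}$. Put $q_0=m^2w/16$, $E=m^2/4-2q_0$ and
\[
 \mu=\tfrac m2\sqrt{1-wx},\qquad\text{so that}\qquad
 \mu^2=E+q_0(\lambda+\lambda^{-1}).
\]
A \emph{resonance point} is a $\lambda$ at which
$2\mu\in\bbZ\setminus\{0\}$. A \emph{Delaunay solution} of this type is a
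solution $u_0(t)$ of~\eqref{eq:gauss}, in the coordinate $\zeta=t+iy$ and
with $q=q_0$, whose first integral
$\fourth u_0'^2+e^{2u_0}+q_0^2e^{-2u_0}$ equals $E$.
\end{definition}

Such a solution is periodic and unique up to translation. It defines an
immersion $f_0$ of $\bbC/2\pi i\bbZ$ which covers the Delaunay surface of
weight $w$ exactly $m$ times. The matrix $X(t)=-i\alpha(\partial_y)=U-V$
has eigenvalues $\pm\mu$.

\begin{definition}
An end of a CMC immersion $f$ is a \emph{Delaunay end of type} $(m,w)$ if,
for some holomorphic coordinate $e^{-\zeta}$ centered at the puncture and
some such $f_0$, the difference $f-f_0$ tends to $0$ in $C^1$ as
$t\to\infty$.
\end{definition}

No rate is assumed. By elliptic regularity for
$f_{tt}+f_{yy}=2f_t\times f_y$, all derivatives converge. Two such
coordinates differ by a constant plus $O(e^{-\zeta})$, so the choice is
immaterial. An end which is an exponentially decaying graph over a Delaunay
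surface, as in~\cite{kks}, is a Delaunay end: its Beltrami coefficient is
H\"older continuous at the puncture, so one may pass to an isothermal
coordinate.

\begin{lemma}\label{lem:trace}
(i) If $u-u_0\to0$ in $C^1$ and $q\to q_0$ on a half cylinder, then the
monodromy of the frame has trace $2\cos2\pi\mu$.

(ii) If $\kappa$ is meromorphic near $\lambda=0$ and
$\cos2\pi\sqrt\kappa=\cos2\pi\mu$, then $\kappa=\mu^2$.
\end{lemma}

\begin{proof}
The trace can be computed along any circle $t=\text{const}$. Letting
$t\to\infty$ proves (i). In (ii), locally $\sqrt\kappa=n\pm\mu$ with
$n\in\bbZ$, so $(\kappa-\mu^2-n^2)^2=4n^2\mu^2$ near $0$. Since $\mu^2$ has
a simple pole at $0$, this forces $n=0$.
\end{proof}

The next lemma rests on the standard spectral analysis of the Delaunay
Jacobi operator; compare~\cite{mp}.

\begin{lemma}\label{lem:floquet}
Let $u_0$ be a Delaunay solution and $a\in\calD^\times$ a resonance point.
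At $\lambda=a$, the periodic system $\psi_t=-\alpha(\partial_t)\psi$ has no
Floquet multiplier of modulus $1$, and its Floquet lines are the eigenlines
of $X(t)$.
\end{lemma}

\begin{proof}
By flatness, the system preserves the two eigenlines of $X(t)$. So they
are spanned by Floquet solutions, whose multipliers are reciprocal. Let
$\psi$ be the one with eigenvalue $\mu$. Then $e^{-i\mu y}\psi(t)$ solves
$d\psi=-\alpha\psi$. For any nonzero solution of the latter equation,
neither component vanishes on an open set, and differentiation gives
\[
 (\psi_1\psi_2)_{\zeta\bar\zeta}
 =-2(e^{2u_0}+q_0^2e^{-2u_0})\psi_1\psi_2 .
\]
Hence $J(t)=\psi_1\psi_2$ is a nonzero Floquet solution of $LJ=-4\mu^2J$,
where
\[
 L=-\partial_t^2-8(e^{2u_0}+q_0^2e^{-2u_0}).
\]

As $\mu^2(a)$ is real and positive, $a$ is real and $\abs{a+a^{-1}}>2$.
Therefore $\mu^2>E+2\abs{q_0}$ or $0<\mu^2<E-2\abs{q_0}$. The functions
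\[
 e^{u_0}+\abs{q_0}e^{-u_0},\qquad e^{u_0}-\abs{q_0}e^{-u_0},\qquad u_0'
\]
are eigenfunctions of $L$ with eigenvalues $-4(E+2\abs{q_0})$,
$-4(E-2\abs{q_0})$ and $0$. The first is positive, so its eigenvalue is the
bottom of the spectrum. If $E>2\abs{q_0}$, the potential of $L$ has half
the period of $u_0$. The other two functions are then antiperiodic with one
zero per period, so their eigenvalues bound the first spectral
gap~\cite{mw}. In either case $-4\mu^2$ lies outside the spectrum, and the
multiplier of $J$ does not have modulus $1$.
\end{proof}

\subsection{Growth of the positive factor}

For a Delaunay solution, let $\calB(t,\lambda)$ solve $\calB_t=-2V\calB$
with $\calB(0)=\id$. It is entire in $\lambda$ and has determinant $1$.
Call $r\in(0,1)$ \emph{good} if $\calC_r$ contains no resonance point and
there are $r'>r$, $\gamma<\half$ and $c$ such that
\begin{equation}\label{eq:growth}
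 \norm{\calB(t,\lambda)}\le ce^{\gamma t}\qquad(t\ge0,\ \abs\lambda\le r')
\end{equation}
for all Delaunay solutions of the given type.

\begin{lemma}\label{lem:growth}
Suppose $\calC_r$ contains no resonance point. Then $r$ is good if it is
small enough. If $m=1$ and $w>0$, then $r$ is good whenever $r<1$, with
constants locally uniform in $w$.
\end{lemma}

\begin{proof}
The gauge $\diag(e^{u_0/2},\sqrt{r'}e^{-u_0/2})$ turns the equation for
$\calB$ into an off-diagonal one, with entries $2\sqrt{r'}q_0e^{-2u_0}$
and $2\lambda e^{2u_0}/\sqrt{r'}$. These are $O(\sqrt{r'})$, which proves
the first claim.

Let $F_0$ be the frame of $u_0$ with $F_0(0)=\id$. Then $F_0\calB$ is
holomorphic in $\zeta$ and equals $e^{iyX(0)}$ for $t=0$, so it is
$e^{\zeta X(0)}$. On $\bbS^1$ this gives $\norm{\calB}=e^{t\mu}$. Since
$\log\norm\calB$ is subharmonic in $\lambda$, it is at most $t$ times the
Poisson integral of $\mu|_{\bbS^1}$. For $m=1$ and $w>0$ we have
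$\mu<\half$ on $\bbS^1\setminus\{1\}$, so this integral is less than
$\half$ in $\calD$.
\end{proof}

\subsection{The asymptotics theorem}

In this subsection we consider~\eqref{eq:ode} in the coordinate $\zeta$,
with $R$ a holomorphic function of $e^{-\zeta}$ near $0$ whose value at $0$
is $\mu^2$. Let $\Psi$ be a solution, holomorphic on
$\calD_\epsilon^\times$, whose monodromy $N$ under
$\zeta\mapsto\zeta+2\pi i$ is a unitary loop. Then $\tr N=2\cos2\pi\mu$.
Define
\[
 K=\frac{\mu}{i\sin2\pi\mu}\bigl(N-\cos(2\pi\mu)\,\id\bigr).
\]
This is meromorphic on $\bbC^\times$, with $K^*=K$, $\det K=-\mu^2$ and
$N=\exp(2\pi iK)$. On $\bbS^1$ it has norm $\abs\mu$. So its poles are
resonance points off $\bbS^1$, and they are simple.

\begin{lemma}\label{lem:compare}
If $r<\epsilon$ is good and $K$ has no pole in $\calA_r$, then there are a
Delaunay solution $u_0$ and $\delta>0$ such that $u-u_0$ and its
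derivatives are $O(e^{-\delta t})$. The estimate is locally uniform when
$w$, $R$ and $\Psi$ vary continuously, provided~\eqref{eq:growth} is.
\end{lemma}

\begin{proof}
Let $A=\left(\begin{smallmatrix}0&\lambda^{-1}\\
\lambda\mu^2&0\end{smallmatrix}\right)$. Near $\calC_r$, the method of
Frobenius gives $\Psi=Se^{\zeta A}P$, with $S$ independent of $\zeta$ and
$P=\id+O(e^{-t})$. There $K=SAS^{-1}$. Factor $Se^{\zeta A}=F_0B_0$ on
$\calC_r$. The loop $e^{iyK}$ is holomorphic on $\calA_r$ and unitary on
$\bbS^1$. Hence $F_0(t+iy)=e^{iyK}F_0(t)$, and $B_0$ depends only on $t$.
So $F_0$ is the frame of a solution $u_0(t)$ with $q=q_0$, for which
$X=F_0^{-1}KF_0$ has eigenvalues $\pm\mu$. This is a Delaunay solution of
type $(m,w)$.

Since $F_0B_0$ is holomorphic in $\zeta$, we have $B_0(t)=\calB(t)B_0(0)$.
By~\eqref{eq:growth} and Cauchy's estimate,
\[
 B_0PB_0^{-1}=\id+O(e^{-\delta t})\quad\text{in }H^1(\calC_r),\qquad
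 \delta=1-2\gamma .
\]
Its positive Iwasawa factor $B_1$ obeys the same estimate. The positive
factor of $\Psi=F_0(B_0PB_0^{-1})B_0$ is $B_1B_0$, so
$u-u_0=O(e^{-\delta t})$. As $q-q_0=O(e^{-t})$, elliptic estimates
for~\eqref{eq:gauss} bound the derivatives. Finally, $P$, $S$ and $B_0(0)$
depend continuously on the data, which gives the uniformity.
\end{proof}

\begin{theorem}\label{thm:asym}
For every such $\Psi$ there is a Delaunay solution $u_0$ of type $(m,w)$
with $u-u_0=O(e^{-\delta t})$. The immersion converges exponentially, with
all derivatives, to a Delaunay immersion of this type.
\end{theorem}

\begin{proof}
Fix a good $r<\epsilon$.

\emph{Step 1: removing the poles.}
Let $a$ be a pole of $K$ with $r<\abs a<1$. Its residue is nilpotent,
because $\det K$ is regular. Take a unitary basis whose first vector spans
the kernel $\ell$ of the residue. Then only $K_{12}$ has a pole at $a$, and
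regularity of $\det K$ gives $K_{21}(a)=0$. So conjugation by
$g_{a,\ell}=\diag(\beta_a,1)$ removes the poles at $a$ and $1/\bar a$ and
creates no others. The monodromy of $\hat g_{a,\ell}\Psi$ is again a
unitary loop, since near $a$ it is the exponential of a holomorphic
matrix. After finitely many such steps, lemma~\ref{lem:compare} applies.

\emph{Step 2: restoring them.}
Each step is undone by a dressing at the resonance point $a$. So it
suffices to show that if $u$ is exponentially asymptotic to a Delaunay
solution $u_0$, then so is the function $\tilde u$ in~\eqref{eq:back}.

Along $y=0$, the vector $\psi$ solves an exponentially small perturbation
of the system in lemma~\ref{lem:floquet}. By Levinson's theorem~\cite{cl},
the line $\bbC\psi$ converges exponentially to one of the eigenlines of
$X(t)$. Since $\psi_y=-i(X(t)+O(e^{-\delta t}))\psi$, the same holds
uniformly for $0\le y\le2\pi$. By~\eqref{eq:back}, $\tilde u$ is
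exponentially asymptotic to a periodic function $\tilde u_0(t)$. As a limit
of translates of $\tilde u$, this function solves~\eqref{eq:gauss} with
$q=q_0$, and the derivatives converge too. Let $\tilde E$ be its first
integral. The dressed monodromy still has trace $2\cos2\pi\mu$, so
lemma~\ref{lem:trace} gives $\tilde E=E$.

\emph{Step 3: the immersion.}
Let $F_0$ be a frame of $u_0$. At $\lambda=1$ both frames are unitary and
$d(FF_0^{-1})=O(e^{-\delta t})$. After a rigid motion we therefore have
$FF_0^{-1}=\id+O(e^{-\delta t})$ there. Since
$df=-2iF(\partial_\lambda\alpha)F^{-1}$, the form $df-df_0$ and its
derivatives decay exponentially. Integrate it and adjust $f_0$ by a
translation.
\end{proof}

\section{The potential of a trinoid}\label{sec:pot}

\subsection{The hypergeometric monodromy}

Fix a triple $W$ of types $(m_k,w_k)$, attached to $0,1,\infty$ in this
order, and put
\begin{equation}\label{eq:RW}
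 R_W=\frac{(\mu_1^2-\fourth)(1-z)+(\mu_2^2-\fourth)z
 +(\mu_3^2-\fourth)z(z-1)}{z^2(z-1)^2}.
\end{equation}
For once-wrapped ends this gives the potential of~\cite{sch}. In the $k$th
cylinder coordinate, $R_W$ becomes $\mu_k^2+O(e^{-\zeta})$.

Let $\Phi$ solve~\eqref{eq:ode} with $R=R_W$ and $\Phi(\half)=\id$. Its
monodromy representation $M$ is holomorphic on $\bbC^\times$. It is
generated by local monodromies with $M_1M_2M_3=\id$ and traces
$t_k=-2\cos2\pi\mu_k$. The usual trace identities give
\begin{equation}\label{eq:Delta}
 \Delta=t_1^2+t_2^2+t_3^2-t_1t_2t_3-4=-\det(M_1M_2-M_2M_1).
\end{equation}
So $M(\lambda)$ is reducible exactly where $\Delta=0$. For real
$t_k\in[-2,2]$, it is irreducible and conjugate into $\SU$ exactly where
$\Delta<0$ \cite{gol}.

\begin{lemma}\label{lem:zeros}
The function $\Delta$ is not identically zero and has infinitely many
zeros in $\calD^\times$. If the weights do not all have the same sign, some
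of these zeros are not real.
\end{lemma}

\begin{proof}
For large $x$, each function $\mu_1\pm\mu_2\pm\mu_3$ is a series
$cx^{1/2}+O(x^{-1/2})$ in $x^{-1/2}$, with
$c=\half\sum\pm m_k\sqrt{-w_k}$. If $c=0$, the corresponding factor of
$\Delta$ tends to $1$. If $c\ne0$, the function takes each large value
$n+\half$, at a point $x\sim n^2/c^2$. Some choice of signs has $c\ne0$.
For weights of both signs, some choice has $c^2\notin\bbR$.
\end{proof}

\begin{definition}
A \emph{unitarizer} is a holomorphic germ $C:(\bbC,0)\to\SL$ such that
$N=CMC^{-1}$ extends to a representation by unitary loops.
\end{definition}

\subsection{The normal form}

\begin{theorem}\label{thm:normal}
For each unitarizer $C$, the solution $C\Phi$ defines a trinoid of type
$W$. This gives a bijection from unitarizers modulo left multiplication by
$\SU$ to trinoids of type $W$ modulo rigid motions.
\end{theorem}

\begin{proof}
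\emph{Step 1: from unitarizers to trinoids.}
On $\bbS^1$ we have $N_k\in\SU$ and $\tr N_k=\pm2+O((\lambda-1)^4)$. Hence
$\norm{N_k\mp\id}^2=2\mp\tr N_k$ vanishes to fourth order at $1$, and the
immersion descends to $\Sigma$. By theorem~\ref{thm:asym} its ends have the
required types.

Multiplying by an element of $\SU$, we can make $C(0)$ upper triangular
with positive diagonal. Then $F(\half)=\id$, so the trinoid determines $F$
and $N$. By Schur's lemma, $N$ determines $C$. This proves injectivity.

\emph{Step 2: a holomorphic section.}
Now let $f$ be any trinoid of type $W$, and $F$ its frame with
$F(\half)=\id$. We seek $\psi:\Sigma\to\bbC^2$ such that $Y=F\psi$ is
holomorphic in $z$, that is, $\psi_{\bar z}=-V\psi$. With
$\psi=(e^{u/2}\phi_1,e^{-u/2}\phi_2)^t$ this reads
\begin{equation}\label{eq:dbar}
 \partial_{\bar z}\phi_1=\bar qe^{-2u}\phi_2,\qquad
 \partial_{\bar z}\phi_2=\lambda e^{2u}\phi_1 .
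\end{equation}
The system is coordinate invariant if $\phi_1$ is a vector field and
$\phi_2$ a function, and then $Y$ transforms as in~\eqref{eq:change}. Regard
$\phi_1$ as a section of the bundle of vector fields on $\bbP^1$ vanishing
at the three punctures, and $\phi_2$ as a section of the trivial bundle.
These bundles have degrees $-1$ and $0$. So on each of them
$\bar\partial:W^{1,3/2}\to L^{3/2}$ has a bounded right inverse, say $T_1$
and $T_2$.

In cylinder coordinates $u$, $q$ and their derivatives are bounded. In a
coordinate $z$ centered at a puncture, and in smooth trivializations of the
two bundles, the coefficients of~\eqref{eq:dbar} are therefore
$O(1/\abs z)$. By Hardy's inequality, multiplication by them is bounded
from $W^{1,3/2}$ to $L^{3/2}$. For small $\lambda$ the equations
\[
 \phi_1=T_1(\bar qe^{-2u}\phi_2),\qquad
 \phi_2=1+\lambda T_2(e^{2u}\phi_1)
\]
are thus solved by a Neumann series. The solution is smooth on $\Sigma$ and
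holomorphic in $\lambda$, and $\phi_2=1$ at $\lambda=0$. On each end,
Hardy's inequality gives $\int\abs\phi^{3/2}e^{-t/2}\,dt\,dy<\infty$. By
interior estimates, $\psi$ and its derivatives are $O(e^{t/3})$ in cylinder
coordinates.

\emph{Step 3: the gauge.}
Let $D=\partial_z+U$ and $B=(\lambda D\psi,\psi)$, so that
$FB=(\lambda Y_z,Y)$. The matrix $B$ is holomorphic at $\lambda=0$, where
it is upper triangular with diagonal $(e^{u/2},e^{-u/2})$. The Wronskian
$\det B=\lambda\det(Y_z,Y)$ is a holomorphic function on $\Sigma$,
independent of the coordinate. On the ends it is $O(e^{2t/3})$, so its
singularities are removable and it is constant in $z$. It equals $1$ at
$\lambda=0$. After dividing $\psi$ by its square root, we have $\det B=1$.
It follows that $Y_{zz}=RY$, where
\[
 R=\lambda\det(Y_z,Y_{zz})=\lambda\det(D\psi,D^2\psi)
\]
is holomorphic on $\Sigma$ and meromorphic at $\lambda=0$.

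\emph{Step 4: the potential.}
The same formula in the $k$th cylinder coordinate shows that there
$R=O(e^{2t/3})$. So it extends holomorphically to $e^{-\zeta}=0$, with a
value $\kappa_k(\lambda)$ which is meromorphic at $\lambda=0$. In this
coordinate the monodromy of $Y$ has trace $2\cos2\pi\sqrt{\kappa_k}$. It is
also the monodromy of $F$, so $\kappa_k=\mu_k^2$ by lemma~\ref{lem:trace}.
Thus $R\,dz^2$ has at most double poles at the three punctures, with the
same leading coefficients as $R_W\,dz^2$. Hence $R=R_W$, and $FB=C\Phi$
with $C=B|_{z=1/2}$. Since $B$ is single valued, $CMC^{-1}$ is the
monodromy of $F$. So $C$ is a unitarizer, and it yields $f$.
\end{proof}

\section{Unitarizers and invariant lattices}\label{sec:lat}

\subsection{The base unitarizer}

The following is the gluing theorem of \cite{sch,skkr} for our monodromy.
We include a proof because the normalization of $G$ is needed later.

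\begin{lemma}\label{lem:glue}
A unitarizer exists if and only if $\Delta\le0$ on $\bbS^1$. In that case
there is a matrix $G$, holomorphic near $\overline\calD$ and invertible on
$\calD$, such that $\tr G^*G=1$ and $C_W=(\det G)^{-1/2}G$ is a unitarizer.
\end{lemma}

\begin{proof}
Necessity follows from~\eqref{eq:Delta}, since a commutator of elements of
$\SU$ lies in $\mathfrak{su}_2$.

Suppose $\Delta\le0$ on $\bbS^1$. At all but finitely many points of
$\bbS^1$, the linear system $M_k^*HM_k=H$, $\tr H=1$ has a unique solution,
and it is positive definite. By Cramer's rule $H$ is meromorphic. Being
bounded, it is analytic on $\bbS^1$. If $\det H(a)=0$, take a unitary basis
whose first vector lies in $\ker H(a)$. Then $H_{12}$ and $H_{21}$ vanish
at $a$, and $H_{11}$ vanishes to second order. So $H=Z^*H_1Z$, with
$Z=\diag(\lambda-a,1)$ and $H_1$ analytic and semidefinite. After finitely
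many such steps the middle factor is definite. Iwasawa factorization of its
square root (the scalar part being factored separately) then gives $H=G^*G$
with $G$ as stated.

The matrices $GM_kG^{-1}$ are holomorphic on $\calD^\times$. They are
unitary on $\bbS^1$, so they have no poles there, and they extend by
reflection to unitary loops.
\end{proof}

We write $f_W$ for the trinoid defined by $C_W$. For once-wrapped ends it
is the trinoid of~\cite{sch}.

\subsection{Lattices}

For $a\in\calD^\times$, let $\calO_a$ be the ring of holomorphic germs at
$a$, and put $\tau=\lambda-a$. A \emph{lattice} is a free
$\calO_a$-module of rank $2$ consisting of meromorphic $\bbC^2$-valued
germs. The classes of lattices modulo scalars are the vertices of a
tree~\cite{ser}, in which the neighbors of $[L]$ correspond to the lines in
$L/\tau L$.

\begin{definition}
$\calT_a$ is the set of classes of $M$-invariant lattices. Its \emph{base
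vertex} is $o=[\calO_a^2]$.
\end{definition}

As the fixed set of a group, $\calT_a$ is a subtree. The neighbors in
$\calT_a$ of $[L]\in\calT_a$ correspond to the invariant lines in
$L/\tau L$. In particular $\calT_a=\{o\}$ if and only if $\Delta(a)\ne0$.

Let $C$ be a unitarizer. The linear system $N_kZ=ZM_k$ has coefficients
holomorphic on $\bbC^\times$, and near $0$ its meromorphic solutions are
the scalar multiples of $C$. So it has a nonzero meromorphic solution on
$\bbC^\times$, and the ratios of the entries of $C$ extend meromorphically
to $\bbC$. Hence
\[
 L_a(C)=[C^{-1}\calO_a^2]\in\calT_a
\]
is well defined. Since $C$ is regular and invertible at $0$, we have
$L_a(C)=o$ for all but finitely many $a\in\calD^\times$.

\begin{theorem}\label{thm:lat}
Suppose $\Delta\le0$ on $\bbS^1$. Then $C\mapsto(L_a(C))$ is a bijection
from unitarizers modulo $\SU$ onto the families
$(L_a)\in\prod_{a\in\calD^\times}\calT_a$ with $L_a=o$ for all but finitely
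many $a$. Modulo $\SU$, each unitarizer is a finite product of simple
factors times $C_W$.
\end{theorem}

\begin{proof}
Suppose $C_1$ and $C_2$ have the same lattices. Let $Z$ be a scalar
multiple of $C_2C_1^{-1}$ which is holomorphic and nowhere zero near
$\overline\calD$. The hypothesis says that $Z$ is invertible on $\calD$. At
all but finitely many points of $\bbS^1$ it intertwines two irreducible
unitary representations, so $Z^*Z$ is scalar. By continuity this holds on
all of $\bbS^1$, and so $Z$ is invertible there too. Then
$(\det Z)^{-1/2}Z=\pm C_2C_1^{-1}$ is holomorphic on $\overline\calD$ and
unitary on $\bbS^1$. By reflection and Liouville's theorem it is constant.

For surjectivity, note that $L_a(C_W)=o$ for all $a$. Let $C$ be any
unitarizer. A neighbor of $L_a(C)$ in $\calT_a$ has the form
$[C^{-1}(\calO_a\ell+\tau\calO_a^2)]$, for a line $\ell$ invariant under
$N(a)$. By lemma~\ref{lem:sf}(ii), $\hat g_{a,\ell}C$ is a unitarizer. Its
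lattice at $a$ is this neighbor, and its other lattices are those of $C$.
Since each $\calT_a$ is connected, every family is reached in finitely many
steps.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $a\in\calD^\times$ be a zero of $\Delta$ of order $d$.

(i) If $2\mu_k(a)\notin\bbZ$ for some $k$, then $\calT_a$ is a path with
$d+1$ vertices.

(ii) If $\mu_k(a)=0$ for some $k$, then $\calT_a$ has two vertices.

(iii) If $2\mu_k(a)\in\bbZ\setminus\{0\}$ for all $k$, then $d\ge4$, and
$\calT_a$ consists of a path with $d-3$ vertices together with all
neighbors of these vertices. In particular it is uncountable.
\end{lemma}

\begin{proof}
Any two of the $M_k$ generate the monodromy, so in (i) and (ii) we may take
$k=1$. Put $P_k=M_k-\half t_k\id$. A lattice is $M$-invariant if and only
if $P_1$ and $P_2$ preserve it. We have $\det P_k=\sin^22\pi\mu_k$ and
$\Delta=-\det[P_1,P_2]$. Also $\mu_k^2$ has nonzero derivative at $a$.

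(i) In a suitable meromorphic basis, $P_1=\diag(\varepsilon,-\varepsilon)$
with $\varepsilon$ a unit, and
$P_2=\left(\begin{smallmatrix}e&b\\c&-e\end{smallmatrix}\right)$. Here
$e\in\calO_a$, because $2\varepsilon e=\tr P_1P_2$. The $P_1$-invariant
classes are $[\calO_ae_1+\tau^j\calO_ae_2]$ with $j\in\bbZ$. They form a
path, the \emph{axis} of $P_1$. Such a class is $P_2$-invariant exactly
when $-\ord b\le j\le\ord c$. Since $\Delta=-4\varepsilon^2bc$, there are
$d+1$ of them.

(ii) Now $\det P_1$ has a simple zero, so $\calO_a[P_1]$ is a discrete
valuation ring with uniformizer $P_1$. Its lattices form a single chain
$P_1^jL$, which contains two classes. Both lie in $\calT_a$, because
$\calT_a\ne\{o\}$.

(iii) Now $t_k=\pm2+O(\tau^2)$, and $\Delta(a)=0$ gives $t_1t_2t_3=8$ at
$a$. Hence $\tr P_1P_2=t_3-\half t_1t_2=O(\tau^2)$. Put $Q_k=P_k/\tau$. The
eigenvalues of $Q_k$ are units, and $\tr Q_1Q_2\in\calO_a$. The computation
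in (i) applies to $Q_1$ and $Q_2$, with $bc=-\det Q_2-e^2\in\calO_a$ of
order $d-4$. So $d\ge4$, and the axes of $Q_1$ and $Q_2$ meet in a path
with $d-3$ vertices.

After rescaling an eigenbasis of $Q_k$, a vertex at distance $n$ from its
axis is spanned by $e_1$ and $\tau^{-n}e_1+e_2$. It is preserved by
$P_k=\tau Q_k$ if and only if $n\le1$. In a tree, the distance to the
intersection of two subtrees that meet is the larger of the distances to
the two. This proves (iii).
\end{proof}

\section{Classifying trinoids}\label{sec:class}

\subsection{Admissible weights}

The sufficiency half of the next lemma follows~\cite{sch}, where the
converse is stated without proof.

\begin{lemma}\label{lem:ineq}
Let $m_1=m_2=m_3=1$. Then $\Delta\le0$ for all $x\in[0,1]$ if and only if
\eqref{eq:neck}--\eqref{eq:weight} hold. In that case $w_k>-3$, and
$\Delta$ vanishes at $x=1$ exactly when one of the
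inequalities~\eqref{eq:neck} is an equality.
\end{lemma}

\begin{proof}
Put $\sigma_k=\sqrt{1-w_kx}$ and
$\rho_k=\half\abs{1-\sigma_k}=\abs{w_k}x/(2+2\sigma_k)$. On $[0,1]$, the
function $\rho_k$ increases from $0$ to $\abs{n_k}$. Since
$t_k=2\cos2\pi\rho_k$,
\[
 \Delta=4\bigl(\cos2\pi\rho_3-\cos2\pi(\rho_1+\rho_2)\bigr)
 \bigl(\cos2\pi\rho_3-\cos2\pi(\rho_1-\rho_2)\bigr).
\]
So for $\rho\in[0,\half]^3$, the condition $\Delta\le0$ is equivalent to
\begin{equation}\label{eq:tet}
 \rho_1+\rho_2+\rho_3\le1,\qquad\rho_i\le\rho_j+\rho_k,
\end{equation}
with $\Delta=0$ exactly when one of these is an equality. Moreover
\eqref{eq:tet} implies $\rho\in[0,\half]^3$.

Suppose $\Delta\le0$ on $[0,1]$. Letting $x\to0$ in~\eqref{eq:tet}
gives~\eqref{eq:weight}. Suppose the least weight $w_i$ is at most $-3$. At
$x=3/\abs{w_i}$ we have $\rho\in[0,\half]^3$ and $\rho_i=\half$, so
$\rho_j+\rho_k=\half$. Since $\abs{w_j}x\le4\rho_j(1+\rho_j)$, and likewise
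for $k$,
\[
 (\abs{w_j}+\abs{w_k})x\le2+4(\rho_j^2+\rho_k^2)<3=\abs{w_i}x .
\]
This contradicts~\eqref{eq:weight}. So all $w_k>-3$, and $\rho$ stays in
$[0,\half]^3$. At $x=1$, \eqref{eq:tet} is~\eqref{eq:neck}.

Conversely, assume \eqref{eq:neck}--\eqref{eq:weight}. The first inequality
in~\eqref{eq:tet} holds by monotonicity. If $w_i$ lies between $w_j$ and
$w_k$, then $\rho_i\le\max(\rho_j,\rho_k)$. Otherwise $\rho_j/\rho_i$ and
$\rho_k/\rho_i$ are monotone in the same direction, because
$\frac d{dx}\log(1+\sigma_k)=(1-\sigma_k^{-1})/(2x)$. Their sum is at least
$1$ at both ends of $[0,1]$, hence throughout.
\end{proof}

\begin{remark}
For general $m_k$, the condition $\Delta\le0$ at $x=0$ says that
$m_1+m_2+m_3$ is odd. All such wrapping numbers occur. Indeed, the formula
for $\Delta$ above then holds with $\rho_k=\abs{\half m_k-\mu_k}$, and
\eqref{eq:tet} is satisfied by $w_k=\varepsilon/m_k$ for small
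$\varepsilon\ne0$.
\end{remark}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $W$ be any triple of types $(m_k,w_k)$.

(i) A trinoid of type $W$ exists if and only if
\[
 \prod_{\pm,\pm}\cos\pi(\mu_1\pm\mu_2\pm\mu_3)\le0
 \qquad\text{for all }x\in[0,1].
\]
For once-wrapped ends this is equivalent to
\eqref{eq:neck}--\eqref{eq:weight}.

(ii) In that case the trinoids of type $W$, modulo rigid motions,
correspond bijectively to the families $(L_a)$, indexed by the zeros $a$ of
$\Delta$ in $\calD^\times$, such that $L_a\in\calT_a$ for all $a$ and
$L_a=o$ for all but finitely many $a$. The trees $\calT_a$ are given by
lemma~\ref{lem:tree}.

(iii) Each of these trinoids is obtained from $f_W$ by finitely many simple
factor dressings along monodromy-invariant lines. Its ends converge
exponentially, with all derivatives.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:normal} identifies trinoids with unitarizers. Then (i)
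follows from lemmas~\ref{lem:glue} and~\ref{lem:ineq}, and (ii) and (iii)
follow from theorems~\ref{thm:lat} and~\ref{thm:asym}.
\end{proof}

Complex conjugation acts on the classification. We have
$\overline{\Phi(\bar z,\bar\lambda)}=\Phi(z,\lambda)$. So if a unitarizer
$C$ yields $u(z)$, then $\overline{C(\bar\lambda)}$ is a unitarizer
yielding $u(\bar z)$. This operation carries the set $\{a: L_a\ne o\}$ to
its conjugate.

\begin{corollary}
Suppose that trinoids of type $W$ exist.

(i) There are infinitely many of them modulo rigid motions.

(ii) For once-wrapped ends there are uncountably many if and only if
$w_1:w_2:w_3=(j_1^2-1):(j_2^2-1):(j_3^2-1)$ for integers $j_k\ge2$ with odd
sum.

(iii) If the weights do not all have the same sign, some of them have no
mirror symmetry fixing each end.
\end{corollary}

\begin{proof}
Part (i) follows from lemma~\ref{lem:zeros}. Uncountably many occur exactly
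when case (iii) of lemma~\ref{lem:tree} does. This means that
$1-w_kx=j_k^2$ for some $x\notin[0,1]$ and positive integers $j_k$ with odd
sum. Since $w_k>-3$, that is the condition in (ii). A symmetry as in (iii)
would induce $z\mapsto\bar z$. It is ruled out by taking $L_a\ne o$ at
exactly one point $a$, with $a$ not real.
\end{proof}

\subsection{Alexandrov embedded trinoids}

A trinoid is \emph{Alexandrov embedded} if its ends are embedded and it
bounds a properly immersed three-manifold on its mean convex side. The ends
are then once wrapped and of positive weight. Let $\calW$ be the set of
such types for which trinoids exist. Since $4n(1-n)$ is increasing and
concave on $[0,\half]$, \eqref{eq:neck} implies~\eqref{eq:weight} for
positive weights. So $\calW$ is a convex set in the coordinates $n_k$. For
$W\in\calW$ put
\[
 x_*=\frac{8(w_2+w_3-w_1)(w_3+w_1-w_2)(w_1+w_2-w_3)}
 {(2w_1w_2+2w_2w_3+2w_3w_1-w_1^2-w_2^2-w_3^2)^2}.
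\]
The expression squared in the denominator is $\sum w_i(w_j+w_k-w_i)$, which
is positive.

\begin{lemma}\label{lem:xstar}
We have $1\le x_*\le1/\max w_k$, and $x_*=1$ exactly when one of the
inequalities~\eqref{eq:neck} is an equality. Let $a_*\in[-1,0)$ be the
point with $x(a_*)=x_*$. If $x_*>1$, then $\calT_{a_*}$ has two vertices.
All resonance points in $\calD^\times$ of the three ends lie in
$\calD_{\abs{a_*}}$.
\end{lemma}

\begin{proof}
With $\sigma_k=\sqrt{1-w_kx}$, the product
$\Pi=\prod_{\pm,\pm}\bigl(1-(\sigma_1\pm\sigma_2\pm\sigma_3)^2\bigr)$ is a
quartic polynomial in $x$. Its leading coefficient is the denominator of
$x_*$, and near $0$ it is $-8x^3\prod(w_j+w_k-w_i)+O(x^4)$. So $\Pi$ is a
positive multiple of $x^3(x-x_*)$. As $\cos(\pi\sigma/2)/(1-\sigma^2)>0$
for $\abs\sigma<3$, the quotient $\Delta/\Pi$ is positive on
$(0,1/\max w_k]$. Thus $\Pi\le0$ at $x=1$, with the case of equality given
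by lemma~\ref{lem:ineq}. At $x=1/\max w_k$, some $\sigma_k$ vanishes, and
$\Pi$ is the square of a real number. This proves the claims about $x_*$.

The zero $x_*$ of $\Delta$ is simple, so lemma~\ref{lem:tree} gives two
vertices. Finally, a resonance point $a\in\calD^\times$ of the $k$th end
has $x(a)\le-3/w_k$. Hence $a>0$ and $a+a^{-1}\ge2+12/w_k$, whereas
$\abs{a_*}+\abs{a_*}^{-1}=4x_*-2<4/w_k$.
\end{proof}

If $x_*>1$, let $\ell$ be the unique line invariant under the monodromy of
$C_W\Phi$ at $a_*$, and put $C_W^\sharp=\hat g_{a_*,\ell}C_W$. If $x_*=1$,
put $C_W^\sharp=C_W$. Let $f_W^\sharp$ be the corresponding trinoid.

\begin{lemma}\label{lem:cont}
Normalize $C_W(0)$ to be upper triangular with positive diagonal, and take
$\beta_{a_*}^{1/2}(0)>0$. Then $C_W$ and $C_W^\sharp$ depend continuously
on $W\in\calW$, locally uniformly on $\calD_{\abs{a_*}}$.
\end{lemma}

\begin{proof}
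Let $G$ be as in lemma~\ref{lem:glue}, so that $\norm G\le1$ on $\calD$. At
a point of $\bbS^1$ where $G$ is invertible, let $d_1\ge d_2$ be its
singular values. In its singular bases, the unitary matrices $GM_kG^{-1}$
have off-diagonal entries of modulus at most $\norm{M_k}d_2/d_1$. As
$d_1^2\ge\half$, equation~\eqref{eq:Delta} gives
$\abs\Delta\le c\abs{\det G}^2$ on $\bbS^1$, with $c$ locally uniform in
$W$. Since $\det G$ has no zero in $\calD$,
\[
 \log\abs{\det G(0)}=\frac1{2\pi}\int_{\bbS^1}\log\abs{\det G}
 \ge\frac1{4\pi}\int_{\bbS^1}\log\frac{\abs\Delta}{c}.
\]
The right side is locally bounded below, because $\Delta$ is holomorphic,
not identically zero, and continuous in $W$.

Let $W_n\to W$. By the theorems of Montel and Hurwitz, a subsequence of
$C_{W_n}$ converges on $\calD$ to a holomorphic map $C:\calD\to\SL$. The
unitary monodromies converge on $\calD^\times$. By reflection and the
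maximum principle, they converge on $\bbC^\times$. So $C$ is a unitarizer
with all $L_a(C)=o$, and $C=C_W$ by theorem~\ref{thm:lat}.

Where $x_*>1$, the line $\ell$ is continuous because it is unique. As
$a_*\to-1$, we have $\beta_{a_*}\to1$ locally uniformly on $\calD$. Hence
$C_W^\sharp$ is continuous too.
\end{proof}

We use three published results.

(A) \cite{kks}; see \cite{gks}. The ends of an Alexandrov embedded CMC
surface of genus zero with three ends are exponentially asymptotic to
unduloids. The surface has a mirror plane, and the Gauss image of each of
its two open halves lies in an open hemisphere bounded by the parallel
equator.

(B) \cite{gks}. Modulo rigid motions, and with labeled ends, there are two
such surfaces with given necksizes if the inequalities~\eqref{eq:neck} are
all strict, and one if they hold with some equality.

(C) \cite[Theorem 1 and its proof]{tra}. There is an Alexandrov embedded
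trinoid whose frame has the monodromy of the solution of~\eqref{eq:ode}
with $\Psi(0)=\id$ and
\[
 R=\frac{(\lambda-1)^2}{\lambda}\sum_{k=1}^3
 \Bigl(\frac{a_k}{(z-p_k)^2}+\frac{b_k}{z-p_k}\Bigr).
\]
Here $a_k$, $b_k$ and $p_k$ are holomorphic functions of
$\lambda\in\overline\calD$, the $p_k$ stay in disjoint discs around the
three ends, and $R=O(z^{-4})$ at infinity.

\begin{theorem}\label{thm:alex}
For every $W\in\calW$, the Alexandrov embedded trinoids of type $W$ are
exactly $f_W$ and $f_W^\sharp$. They coincide if and only if one of the
inequalities~\eqref{eq:neck} is an equality.
\end{theorem}

\begin{proof}
Let $f$ be $f_W$ or $f_W^\sharp$. Its lattices are invariant under
conjugation, so $u(\bar z)=u(z)$. Also $q(\bar z)=\overline{q(z)}$.
Therefore $z\mapsto\bar z$ is induced by the reflection in a plane, whose
unit normal $e$ is the conormal of $f$ along the real axis. Let $h$ be the
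height of $f$ over this plane, and $\nu$ the $e$-component of the mean
curvature normal. Both vanish on the real axis, and $\nu$ is a Jacobi
field. Call $f$ a \emph{bigraph} if $\nu$ has no zero in the open upper
half plane $\Sigma^+$.

\emph{Step 1: bigraphs are Alexandrov embedded.}
Choose the sign of $e$ so that $\nu<0$ on $\Sigma^+$. The Laplacian of $h$
is $2\nu$, so $h$ is superharmonic. It is bounded, because $f_y$ is bounded
on the ends. Hence $h>0$ on $\Sigma^+$. Let $\bar f$ be the projection of
$f$ to the mirror plane. It is an immersion on $\Sigma^+$. By Hopf's lemma
$\nu$ vanishes to exactly first order on the real axis, so $\bar f$ has a
fold there. Thus $(z,s)\mapsto\bar f(z)+se$ properly immerses the
three-manifold
$\{(z,s): z\in\Sigma,\ \operatorname{Im}z\ge0,\ \abs s\le h(z)\}$. Its
boundary is $f$, and it lies on the mean convex side. The ends are embedded
because they converge in $C^1$ to unduloids.

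\emph{Step 2: being a bigraph is open and closed in $W$.}
By lemma~\ref{lem:cont}, $\nu$ depends continuously on $W$, in $C^1$ on
compact sets. Fix $W_0$. By lemma~\ref{lem:xstar}, there is an
$r<\abs{a_*}$ such that $\overline{\calA_r}\setminus\bbS^1$ contains no
resonance point, for all $W$ near $W_0$. This $r$ is good by
lemma~\ref{lem:growth}. So lemma~\ref{lem:compare} applies at each end,
uniformly for $W$ near $W_0$.

Consequently, on each band $t_1\le t\le t_1+1$ with $t_1$ large, $f$ is
$C^2$-close to a piece of an unduloid, uniformly in $t_1$ and $W$. There
$\nu$ is $C^1$-close to $\pm c(t)\sin y$, where
$c=2(e^{u_0}+q_0e^{-u_0})\ge\sqrt{w_k}$ is the radial component of the
normal of the unduloid. Since $\nu=0$ for $y\in\pi\bbZ$, it has no other
zero. So $\nu$ has no zero in $\Sigma^+$ outside a compact subset of
$\Sigma$, which can be fixed for $W$ near $W_0$.

On that compact set, Hopf's lemma shows that the bigraph condition is
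stable under $C^1$-small changes of $\nu$. This proves openness. In a limit
of bigraphs, $\nu$ does not change sign on $\Sigma^+$ and is not
identically zero. By the strong maximum principle it has no zero there.
This proves closedness.

\emph{Step 3: one bigraph.}
Let $f$ be the trinoid in (C) and $W$ its type. The M\"obius transformation
taking $p_1,p_2,p_3$ to $0,1,\infty$ depends holomorphically on $\lambda$.
It turns $R$ into~\eqref{eq:RW}, with $\mu_k^2$ replaced by
$\kappa_k=\fourth+\lambda^{-1}(\lambda-1)^2a_k$. By lemma~\ref{lem:trace},
$\kappa_k=\mu_k^2$. So near each $a\in\calD^\times$, the monodromy of $f$
is conjugate to $M$ by an invertible holomorphic matrix. By Schur's lemma
all its lattices are $o$, and theorem~\ref{thm:main} gives $f=f_W$. The
mirror in (A) fixes each end, since the Gauss image of an unduloid end lies
in no open hemisphere. It therefore induces $z\mapsto\bar z$, and $f_W$ is
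a bigraph.

\emph{Step 4: conclusion.}
As $\calW$ is connected, every $f_W$ is a bigraph. We have
$f_W^\sharp=f_W$ where $x_*=1$, for instance at $n_1=n_2=n_3=\frac13$. So
every $f_W^\sharp$ is a bigraph as well. By step~1, both are Alexandrov
embedded. When $x_*>1$ they are distinct by theorem~\ref{thm:main}, and by
(B) there are no others.
\end{proof}

\section{Open questions}

1. For which $W\in\calW$ are $f_W$ and $f_W^\sharp$ embedded?

2. With four or more ends, the local traces no longer determine the
monodromy, and our classification does not apply. What replaces it?

3. Carry out the classification in $\bbS^3$ and $H^3$, where trinoids are
constructed in~\cite{skkr}.

\end{document}
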